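\documentclass[11pt, a4paper]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\VP}{\mathcal P}
\newcommand{\MA}{\mathcal M}
\newcommand{\HH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\spow}[1]{^{\langle #1\rangle}}

\title{The Minimal Volume Product of Subspaces of $L_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $1<p<\infty$ we prove that $\ell_p^n$ has the smallest volume product among all $n$-dimensional subspaces of $L_p$, and that it is the only minimizer when $p\neq2$. This solves Mahler's problem in the class of $L_p$-zonoids. The limiting cases $p=1$ and $p=\infty$ of the inequality are Reisner's inequality for zonoids and the symmetric Mahler inequality. We also prove a sharp functional version for sums of powers of linear forms with different exponents. The proof estimates the complex Monge--Amp\`ere mass of a potential built from the dilates of a planar domain.
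\end{abstract}

\maketitle

\section{Introduction}

Let $K\subset\R^n$ be an origin-symmetric convex body and let $K^\circ$ be its polar. The volume product
\[
\VP(K)=\vol(K)\vol(K^\circ)
\]
is invariant under invertible linear maps, and by the Blaschke--Santal\'o inequality it is largest for ellipsoids. In 1939 Mahler \cite{Mahler} conjectured that
\begin{equation}\label{ineq_mahler}
\VP(K)\geq \VP(B_1^n)=\frac{4^n}{n!},
\end{equation}
where $B_p^n$ denotes the unit ball of $\ell_p^n$. Saint-Raymond \cite{SR} proved this for unconditional bodies. Bourgain and Milman \cite{BM} proved it up to a factor $c^n$, and other proofs of their theorem were given by Kuperberg \cite{Kup} and Nazarov \cite{Naz}. Iriyeh and Shibata \cite{IS} settled the case $n=3$, and a proof in every dimension appeared recently in \cite{OAI1}.

One of the first sharp results was obtained by Reisner \cite{Reisner}; see also \cite{GMR}. He proved \eqref{ineq_mahler} for zonoids, with equality only for parallelotopes. In the language of normed spaces, $\ell_1^n$ is the only minimizer of the volume product among the $n$-dimensional subspaces of $L_1$. In this paper we solve the corresponding problem in $L_p$. Throughout, $p'=p/(p-1)$.

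\begin{definition}
Let $1\leq p<\infty$ and let $\mu$ be a finite Borel measure on $S^{n-1}$ that is not concentrated on a linear hyperplane. The $L_p$-zonoid $Z_p(\mu)$ is the convex body whose support function satisfies
\[
h(Z_p(\mu),x)^p=\int_{S^{n-1}}|\langle b,x\rangle|^p\,d\mu(b).
\]
\end{definition}

The polars of these bodies are exactly the unit balls of the $n$-dimensional subspaces of $L_p$. The class of $L_p$-zonoids contains the $L_p$-centroid bodies and the $L_p$-projection bodies. For $p=2$ it consists of the ellipsoids, and as $p\to\infty$ it approximates every origin-symmetric convex body.

Sharp estimates for each of the two volumes are well known. If $\int b\otimes b\,d\mu(b)$ is the identity, then
\begin{equation}\label{ineq_ballbarthe}
\vol(Z_p(\mu)^\circ)\leq\vol(B_p^n),\qquad \vol(Z_p(\mu))\geq\vol(B_{p'}^n).
\end{equation}
These inequalities are due to Ball \cite{Ball} and Barthe \cite{Barthe}, and for general measures, with the equality cases, to Lutwak, Yang and Zhang \cite{LYZ}. They point in opposite directions, so they do not bound the product.

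The closest extension of Reisner's theorem that we know is due to Campi and Gronchi \cite{CG}; see also \cite{Web}. If $Z_p$ is the $L_p$-sum of finitely many segments $[-b_j,b_j]$ spanning $\R^n$ and $Z_1$ is their Minkowski sum, they proved that
\begin{equation}\label{ineq_cg}
\vol(Z_1)\vol(Z_p^\circ)\geq2^n\vol(B_p^n),\qquad
\frac{\vol(Z_p)}{\vol(Z_1)}\leq\frac{\vol(B_{p'}^n)}{2^n}.
\end{equation}
Again the two inequalities cannot be combined into a lower bound for $\VP(Z_p)$. To our knowledge, the minimum of $\VP$ on $L_p$-zonoids has remained undetermined for every $p\in(1,\infty)$ other than $2$.

\begin{theorem}\label{thm_bodies}
Let $1<p<\infty$ and let $Z=Z_p(\mu)$ be an $L_p$-zonoid in $\R^n$. Then
\begin{equation}\label{ineq_main}
\vol(Z)\vol(Z^\circ)\geq\vol(B_p^n)\vol(B_{p'}^n).
\end{equation}
For $p\neq2$ the following are equivalent: equality holds in \eqref{ineq_main}; the measure $\mu$ is supported on $n$ lines through the origin; the body $Z$ is a linear image of $B_{p'}^n$.
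\end{theorem}

To compare \eqref{ineq_main} with \eqref{ineq_mahler}, set
\[
c_p=\int_\R e^{-|s|^p/p}\,ds\int_\R e^{-|t|^{p'}/p'}\,dt
=4\,p^{1/p}(p')^{1/p'}\,\Gamma(1+\tfrac1p)\,\Gamma(1+\tfrac1{p'}).
\]
Then $c_p>4$, $c_2=2\pi$, and $(n!\,\VP(B_p^n))^{1/n}\to c_p$ as $n\to\infty$. Thus for fixed $p$ the bound \eqref{ineq_main} exceeds Mahler's by a factor that is exponential in the dimension. Letting $p\to1$ we recover Reisner's inequality, and letting $p\to\infty$ we recover \eqref{ineq_mahler}. Theorem \ref{thm_bodies} also links the earlier estimates: it shows that the first inequality in \eqref{ineq_ballbarthe} implies the second, and that the second inequality in \eqref{ineq_cg} implies the first.

A particular case concerns sections and projections of $\ell_p$ balls. We write $P_E$ for the orthogonal projection onto $E$.

\begin{corollary}\label{cor_sections}
Let $1<p<\infty$ and let $E\subseteq\R^N$ be a subspace of dimension $n$. Then
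\[
\vol(B_p^N\cap E)\vol(P_EB_{p'}^N)\geq\vol(B_p^n)\vol(B_{p'}^n).
\]
For $p\neq2$, equality holds exactly when $E$ is spanned by vectors with disjoint supports.
\end{corollary}

The method allows a different exponent for each linear form, and this gives a functional inequality for the Legendre transform $V^*$.

\begin{theorem}\label{thm_functions}
Let $b_1,\ldots,b_N$ be non-zero vectors spanning $\R^n$, let $p_1,\ldots,p_N\in(1,\infty)$, and put
\[
V(x)=\sum_{j=1}^N\frac{|\langle b_j,x\rangle|^{p_j}}{p_j}.
\]
Then
\[
\int_{\R^n}e^{-V}\int_{\R^n}e^{-V^*}\geq\min_I\prod_{i\in I}c_{p_i},
\]
where $I$ runs over the index sets for which $(b_i)_{i\in I}$ is a basis of $\R^n$. Equality holds when $N=n$.
\end{theorem}

The general scheme of the proof comes from the work on the symmetric Mahler conjecture in \cite{OAI1,OAI2}. One complexifies $\R^n$ and chooses a planar domain whose harmonic measure has a prescribed projection. The Monge--Amp\`ere mass forced by a logarithmic pole is then converted into volume in $\R^n\times\R^n$ by a map that is monotone in the real part. For $p=\infty$ a single domain and its Green function suffice. For finite $p$, all the level curves of $|s|^p/p+|t|^{p'}/p'$ have to be matched at the same time.

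Our main observation is that this can be done with the dilates of one domain. We obtain the domain by applying Gross's conformal embedding \cite{Gross} to the $p$-sine function, and the concavity of that function makes it star-shaped. Its dilates then form a Hele-Shaw flow in the sense of Richardson \cite{Rich}, for a suitable weight, and the potentials of this flow replace the Green function. The description of such flows by envelopes with prescribed poles, and the formula for envelopes on a product, are due to Ross and Witt Nystr\"om \cite{RWN1,RWN2}. The lower bound for the mass is a form of Demailly's comparison theorem \cite{Dem}. We prove everything we need from these sources.

Section \ref{sec_notation} collects notation and a comparison lemma. The planar domain and its potentials are constructed in Section \ref{sec_planar}. Section \ref{sec_functional} contains the main estimate and the proof of Theorem \ref{thm_functions}. Theorem \ref{thm_bodies} and its corollary are proved in Section \ref{sec_bodies}, and Section \ref{sec_open} lists two remaining questions.

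\section{Notation and Preliminaries}\label{sec_notation}

For convex bodies we follow \cite{Schneider}. We write $t\spow{\alpha}=\operatorname{sgn}(t)|t|^\alpha$ and $\psi_p(t)=|t|^p/p$. Young's inequality reads
\begin{equation}\label{ineq_young}
st\leq\psi_p(s)+\psi_{p'}(t),\qquad\text{with equality exactly when } s=t\spow{p'-1}.
\end{equation}

Let $V:\R^n\to[0,\infty)$ be an even convex function of superlinear growth with $V(0)=0$, and let $V^*(y)=\max_\xi(\langle\xi,y\rangle-V(\xi))$. For $h>0$ consider the convex body
\[
\Sigma_h(V)=\{(x,y)\in\R^n\times\R^n: V(x)+V^*(y)\leq h\}.
\]
Since $(V/h)^*(y)=V^*(hy)/h$, we have $\vol(\Sigma_h(V))=h^n\vol(\Sigma_1(V/h))$. Therefore
\begin{equation}\label{eq_layer}
\int_{\R^n}e^{-V}\int_{\R^n}e^{-V^*}=\int_0^\infty e^{-h}h^n\vol(\Sigma_1(V/h))\,dh .
\end{equation}

Suppose that $V=\psi_p(h(Z,\cdot))$ for an origin-symmetric convex body $Z$. Then $V^*=\psi_{p'}(h(Z^\circ,\cdot))$. By homogeneity $\vol(\Sigma_1(V/h))$ does not depend on $h$, so the right-hand side of \eqref{eq_layer} is $n!\vol(\Sigma_1(V))$. The left-hand side is $\VP(Z)$ times a constant depending only on $n$ and $p$, and it equals $c_p^n$ for $Z=B_{p'}^n$. Hence
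\begin{equation}\label{eq_phase}
\frac{\VP(Z)}{\VP(B_p^n)}=\frac{n!\vol(\Sigma_1(V))}{c_p^n}.
\end{equation}
In particular, $c_p$ is the area of the planar set $\{\psi_p(s)+\psi_{p'}(t)\leq1\}$. This set strictly contains $[-1,1]^2$, so $c_p>4$.

We pass to limits by means of the following consequence of the regularity of Lebesgue measure. If $A$ is compact and every neighbourhood of $A$ contains all but finitely many of the measurable sets $A_k$, then
\begin{equation}\label{ineq_usc}
\limsup_k\vol(A_k)\leq\vol(A).
\end{equation}

Points of $\C^n$ are written $z=u+ix$ with $u,x\in\R^n$. For $b\in\R^n$ we put $\langle b,z\rangle=\langle b,u\rangle+i\langle b,x\rangle$. For a smooth real function $f$ on $\C^n$ let
\[
\MA(f)=\det\Big(4\frac{\partial^2f}{\partial z_k\partial\bar z_l}\Big).
\]
This is the Laplacian when $n=1$, and it is non-negative when $f$ is plurisubharmonic. For real vectors $b_j$ and smooth functions $f_j$ on $\C$,
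\begin{equation}\label{eq_ridge}
\MA\Big(\sum_jf_j(\langle b_j,z\rangle)\Big)=\det\Big(\sum_j\Delta f_j(\langle b_j,z\rangle)\,b_j\otimes b_j\Big).
\end{equation}
If $P:\C^n\to\C^n$ is holomorphic, then $\MA(f\circ P)=|\det P'|^2\,\MA(f)\circ P$. For $f(z)=\frac12\log(|z|^2+\eps^2)$ one computes $\MA(f)=2^n\eps^2(|z|^2+\eps^2)^{-n-1}$, and so
\begin{equation}\label{eq_model}
\int_{|z|<\rho}\MA(f)=\frac{(2\pi)^n}{n!}\Big(\frac{\rho^2}{\rho^2+\eps^2}\Big)^n .
\end{equation}

\begin{lemma}\label{lem_mass}
Let $O'\subseteq O\subset\C^n$ be bounded open sets. Let $\Psi$ and $W$ be plurisubharmonic on $\C^n$, with $\Psi$ smooth and $W$ continuous. Assume that $W-\Psi$ has compact support in $O$ and that $W$ is smooth on $O'$. Then
\[
\int_{O'}\MA(W)\leq\int_O\MA(\Psi).
\]
\end{lemma}

\begin{proof}
Let $W_\delta$ and $\Psi_\delta$ be the convolutions with a standard mollifier at scale $\delta$. They are smooth and plurisubharmonic, and for small $\delta$ their difference has compact support in $O$. The form $(dd^cW_\delta)^n-(dd^c\Psi_\delta)^n$ is the exterior derivative of
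\[
d^c(W_\delta-\Psi_\delta)\wedge\sum_{k=0}^{n-1}(dd^cW_\delta)^k\wedge(dd^c\Psi_\delta)^{n-1-k}.
\]
Stokes' theorem therefore gives $\int_O\MA(\Psi_\delta)=\int_O\MA(W_\delta)\geq\int_{O'}\MA(W_\delta)$. Now let $\delta\to0$, using uniform convergence on the left and Fatou's lemma on the right.
\end{proof}

\section{The Planar Domain and its Potentials}\label{sec_planar}

In this section $p\in(1,\infty)$ is fixed. We parametrize the curve $\psi_p(s)+\psi_{p'}(t)=1$ by its Hamiltonian flow. On $[0,\pi/2]$ let $s(\theta)$ be the inverse of the function
\[
\sigma\mapsto\frac1\kappa\int_0^\sigma\big(p'(1-v^p/p)\big)^{-1/p}dv,\qquad0\leq\sigma\leq p^{1/p},
\]
where $\kappa>0$ is chosen so that the range of this function is $[0,\pi/2]$. Let $t(\theta)\geq0$ be determined by $\psi_p(s)+\psi_{p'}(t)=1$. Extend both functions to $\R$ so that $s$ is odd, $t$ is even, $s(\pi-\theta)=s(\theta)$ and $t(\pi-\theta)=-t(\theta)$. They are $2\pi$-periodic and of class $C^1$, and
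\begin{equation}\label{eq_flow}
s'=\kappa\,t\spow{p'-1},\qquad t'=-\kappa\,s\spow{p-1}.
\end{equation}
In particular, $s'$ is even, H\"older continuous and strictly decreasing on $[0,\pi]$.

The map
\begin{equation}\label{eq_actionangle}
(h,\theta)\mapsto\big(h^{1/p}s(\theta),\,h^{1/p'}t(\theta)\big)
\end{equation}
is a bijection from $(0,\infty)\times\R/2\pi\mathbb Z$ onto $\R^2\setminus\{0\}$. By \eqref{eq_flow} its Jacobian is $st'/p-ts'/p'=-\kappa$. Computing the area of the image of $\{h\leq1\}$ we find
\[
c_p=2\pi\kappa .
\]

The Fourier series $s(\theta)=\sum_{k\text{ odd}}a_k\sin k\theta$ converges absolutely. Define
\[
F(w)=\sum_{k\text{ odd}}a_kw^k\quad(|w|\leq1),\qquad r(\theta)=\sum_{k\text{ odd}}a_k\cos k\theta ,
\]
so that $F(e^{i\theta})=r(\theta)+is(\theta)$.

\begin{lemma}\label{lem_domain}
The functions $r$ and $t$ have the same sign. The curve $\theta\mapsto F(e^{i\theta})$ avoids the origin and meets every ray from the origin exactly once, and $F$ maps the open unit disc conformally onto the domain $D$ bounded by this curve.
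\end{lemma}

\begin{proof}
The derivative $r'$ is minus the conjugate function of $s'$. Since $s'$ is even and H\"older continuous, the integral formula for the conjugate function (see \cite{Zyg}) gives
\[
r'(\theta)=-\frac{\sin\theta}{\pi}\int_0^\pi\frac{s'(\beta)-s'(\theta)}{\cos\beta-\cos\theta}\,d\beta,\qquad0<\theta<\pi .
\]
Both $s'$ and the cosine are strictly decreasing on $[0,\pi]$, so the integrand is positive. Thus $r$ is strictly decreasing on $[0,\pi]$. As $r$ is even and $r(\pi/2)=0$, it has the sign of $t$.

On $[0,\pi/2]$ the function $r$ decreases strictly to $0$ and $s$ increases strictly from $0$. Hence $F(e^{i\theta})\neq0$, and its argument increases strictly from $0$ to $\pi/2$. The symmetries $F(\bar w)=\overline{F(w)}$ and $F(-w)=-F(w)$ give the same behaviour in the other quadrants. We obtain a positively oriented Jordan curve, and the last assertion follows from the argument principle.
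\end{proof}

By the lemma, $(h,\theta)\mapsto h^{1/p}F(e^{i\theta})$ is a homeomorphism from $(0,\infty)\times\R/2\pi\mathbb Z$ onto $\C\setminus\{0\}$.

\begin{definition}
For $\zeta=h^{1/p}F(e^{i\theta})$ put $H(\zeta)=h$ and $\eta(\zeta)=h^{1/p'}t(\theta)$, and let $H(0)=\eta(0)=0$. Let $\varrho$ be the measure on $\C$ that is the image of $\kappa\,dh\,d\theta$.
\end{definition}

The functions $H$ and $\eta$ are continuous, $\{H<h\}=h^{1/p}D$, and for real $\lambda$
\begin{equation}\label{eq_homog}
H(\lambda\zeta)=|\lambda|^pH(\zeta),\qquad\eta(\lambda\zeta)=\lambda\spow{p-1}\eta(\zeta).
\end{equation}
By construction,
\begin{equation}\label{eq_energy}
\psi_p(\im\zeta)+\psi_{p'}(\eta(\zeta))=H(\zeta).
\end{equation}

\begin{lemma}\label{lem_eta}
For each $x\in\R$ the function $u\mapsto\eta(u+ix)$ is strictly increasing, and $\partial_u\eta=\varrho$ in the sense of distributions on $\C$.
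\end{lemma}

\begin{proof}
In the coordinates $(h,\theta)$ the map $\Lambda(\zeta)=(\im\zeta,\eta(\zeta))$ is \eqref{eq_actionangle}. It is therefore a continuous bijection from $\C$ onto $\R^2$ that sends $\varrho$ to Lebesgue measure. In particular $u\mapsto\eta(u+ix)$ is a continuous bijection of $\R$. It has the sign of $u$ by Lemma \ref{lem_domain}, so it is strictly increasing. For a test function $\chi$,
\begin{align*}
\int\chi\,d\varrho&=\iint\chi(\Lambda^{-1}(x,y))\,dy\,dx\\
&=\iint\chi(u+ix)\,d_u\eta(u+ix)\,dx=-\iint\eta\,\partial_u\chi\,du\,dx. \qedhere
\end{align*}
\end{proof}

Thus $\varrho$ has two descriptions. It is the derivative of $\eta$ in the real direction, and it is a superposition of the harmonic measures of the domains $h^{1/p}D$. The second description allows us to move its mass to the origin without changing its potential outside. For $0\leq\tau\leq1$ let
\[
\nu_\tau=c_p\tau\,\delta_0+\varrho|_{\{\tau<H<1\}},\qquad
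\Phi_\tau(\zeta)=\frac1{2\pi}\int\log|\zeta-\xi|\,d\nu_\tau(\xi).
\]
Then $\Delta\Phi_\tau=\nu_\tau\geq0$ and $\Delta\Phi_0\leq\varrho$.

\begin{lemma}\label{lem_potentials}
If $H(\zeta)\geq\tau$, then $\Phi_\tau(\zeta)=\Phi_0(\zeta)$. Moreover, for each $R>0$ there is a constant $C$ such that for $0\leq\tau\leq1$ and $0<|\zeta|\leq R$,
\[
\Phi_0(\zeta)\geq-C,\qquad\Phi_\tau(\zeta)\leq\kappa\tau\log|\zeta|+C .
\]
\end{lemma}

\begin{proof}
For $\zeta\neq0$ we have
\[
\Phi_\tau(\zeta)=\kappa\tau\log|\zeta|+\kappa\int_\tau^1\phi_h(\zeta)\,dh,
\]
where
\[
\phi_h(\zeta)=\frac1{2\pi}\int_0^{2\pi}\log|\zeta-h^{1/p}F(e^{i\theta})|\,d\theta .
\]
The upper bound follows because $\phi_h(\zeta)\leq\log(R+\max|F|)$.

If $h<H(\zeta)$, the function $w\mapsto\zeta-h^{1/p}F(w)$ has no zero in the closed unit disc, so $\phi_h(\zeta)=\log|\zeta|$. This proves the first assertion.

If $h>H(\zeta)$, the same function has exactly one zero $w_0$, and $0<|w_0|<1$. Jensen's formula gives
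\[
\phi_h(\zeta)=\log|\zeta/w_0|=\log|h^{1/p}F(w_0)/w_0|.
\]
Let $d=\min_\theta|F(e^{i\theta})|>0$. The function $F(w)/w$ has no zeros, so its modulus is at least $d$ in the disc. In both cases we get $\phi_h(\zeta)\geq\frac1p\log h+\log d$. This is integrable on $(0,1)$, and the lower bound follows.
\end{proof}

\section{The Functional Inequality}\label{sec_functional}

Let $b_j$ and $p_j$ be as in Theorem \ref{thm_functions}. Denote by $\kappa_j,H_j,\eta_j,\varrho_j,\Phi_{j,\tau}$ the objects of Section \ref{sec_planar} for the exponent $p_j$. For $z=u+ix\in\C^n$ write $\zeta_j=\langle b_j,z\rangle$, and define
\[
\HH(z)=\sum_{j=1}^NH_j(\zeta_j),\qquad
T(z)=\Big(x,\ \sum_{j=1}^N\eta_j(\zeta_j)\,b_j\Big)\in\R^n\times\R^n .
\]
Since the $b_j$ span $\R^n$, the sublevel sets of $\HH$ are compact.

\begin{proposition}\label{prop_main}
With this notation,
\[
\vol\big(T(\{\HH\leq1\})\big)\geq\frac1{n!}\min_I\prod_{i\in I}c_{p_i}.
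\]
\end{proposition}

\begin{proof}
Go through the vectors in increasing order of $\kappa_j$ and keep each one that is linearly independent of those already kept. After relabelling, we obtain a basis $b_1,\ldots,b_n$ such that
\begin{equation}\label{eq_greedy}
b_j\in\operatorname{span}\{b_k: k\leq n,\ \kappa_k\leq\kappa_j\}\qquad\text{for every } j.
\end{equation}
Fix $\beta>0$ and $0<\gamma<1$, and choose positive integers $m,m_1,\ldots,m_n$ with
\[
\gamma^2\kappa_k\leq m_k/m\leq\gamma\kappa_k,\qquad k=1,\ldots,n.
\]
Let $O=\{\HH<1+2\beta\}$ and $Q=\{\HH\leq1+\beta\}$. For $0<\eps<1$, a superscript $\eps$ denotes convolution on $\C$ with a fixed standard mollifier, rescaled to be supported in the disc of radius $\eps$. No constant below depends on $\eps$.

\medskip
\noindent\emph{Step 1: a potential and its envelope.} Define
\[
\Psi(z)=\sum_{j=1}^N\Phi_{j,0}^\eps(\zeta_j),\qquad
\widetilde\Psi(z)=\max_{\substack{\tau_1,\ldots,\tau_N\geq0\\ \tau_1+\cdots+\tau_N=1}}\ \sum_{j=1}^N\Phi_{j,\tau_j}^\eps(\zeta_j).
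\]
Each $\Phi^\eps_{j,\tau}$ is smooth and subharmonic. It is jointly continuous in $(\tau,\zeta)$, because $\nu_\tau$ is continuous in total variation. Hence $\Psi$ is smooth and plurisubharmonic, and $\widetilde\Psi$ is continuous and plurisubharmonic. The formulas for $\phi_h$ in the proof of Lemma \ref{lem_potentials} show that $\phi_h\geq\log|\zeta|$ for $h\neq H(\zeta)$. It follows that $\Phi_{j,\tau}\leq\Phi_{j,0}$, and so $\widetilde\Psi\leq\Psi$.

We claim that for small $\eps$,
\begin{equation}\label{eq_contact}
\widetilde\Psi=\Psi\quad\text{on } O\setminus Q.
\end{equation}
Let $z\in O\setminus Q$ and let $h_j$ be the minimum of $H_j$ on the closed disc of radius $\eps$ around $\zeta_j$. By uniform continuity, $\sum_jh_j\geq1$ once $\eps$ is small, independently of $z$. Choose $\tau_j\in[0,h_j]$ with $\sum_j\tau_j=1$. By Lemma \ref{lem_potentials}, $\Phi_{j,\tau_j}=\Phi_{j,0}$ on that disc. Hence $\Phi^\eps_{j,\tau_j}(\zeta_j)=\Phi^\eps_{j,0}(\zeta_j)$ for every $j$, which proves the claim.

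\medskip
\noindent\emph{Step 2: the mass of $\Psi$.} Put
\[
P(z)=(\zeta_1^{m_1},\ldots,\zeta_n^{m_n}),\qquad\Theta(z)=(|P(z)|^2+\eps^2)^{1/(2m)}.
\]
For $k\leq n$, both $|\zeta_k|$ and $\eps$ are at most $\Theta^{m/m_k}$. Suppose that $\Theta(z)\leq1$. If $\kappa_k\leq\kappa_j$, then $m_k/m\leq\gamma\kappa_j$, so \eqref{eq_greedy} gives
\[
|\zeta_j|+\eps\leq C\,\Theta^{1/(\gamma\kappa_j)}\qquad\text{for every } j.
\]
By Lemma \ref{lem_potentials} we have $\Phi^\eps_{j,\tau}(\zeta_j)\leq\tau\kappa_j\log(|\zeta_j|+\eps)+C$. Since the $\tau_j$ add up to one, we conclude that
\begin{equation}\label{ineq_pole}
\widetilde\Psi\leq\frac1\gamma\log\Theta+C'\qquad\text{where }\Theta\leq1.
\end{equation}

The same lemma shows that $\Psi$ is bounded below on $O$, uniformly in $\eps$. We can therefore choose a constant $A$ so that the smooth plurisubharmonic function $v=\log\Theta-A$ satisfies $v<\Psi$ on $O$. On the other hand, \eqref{ineq_pole} and $\gamma<1$ show that $v>\widetilde\Psi$ wherever $\Theta$ is small enough. Thus there is $\rho>0$ such that, for all $\eps<\rho$,
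\[
v>\widetilde\Psi\quad\text{on } O':=\{|P|<\rho\}\subset Q.
\]

Define $W=\max(\widetilde\Psi,v)$ on $O$ and $W=\Psi$ outside $Q$. By \eqref{eq_contact} the two definitions agree on $O\setminus Q$. So $W$ is continuous and plurisubharmonic on $\C^n$, it equals $v$ on $O'$, and Lemma \ref{lem_mass} applies. Almost every point of $\C^n$ has $m_1\cdots m_n$ preimages under $P$. By \eqref{eq_model},
\begin{equation}\label{ineq_masslower}
\begin{split}
\int_O\MA(\Psi)\geq\int_{O'}\MA(v)
&=\frac{m_1\cdots m_n}{m^n}\,\frac{(2\pi)^n}{n!}\Big(\frac{\rho^2}{\rho^2+\eps^2}\Big)^n\\
&\geq\frac{\gamma^{2n}}{n!}\Big(\frac{\rho^2}{\rho^2+\eps^2}\Big)^n\prod_{k=1}^nc_{p_k}.
\end{split}
\end{equation}

\medskip
\noindent\emph{Step 3: from mass to volume.} Consider the smooth map
\[
T^\eps(u+ix)=(x,Y^\eps(u,x)),\qquad Y^\eps(u,x)=\sum_{j=1}^N\eta_j^\eps(\zeta_j)\,b_j .
\]
By Lemma \ref{lem_eta}, each $\eta_j^\eps$ is strictly increasing in the real direction. Since the $b_j$ span $\R^n$,
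\begin{equation}\label{ineq_monotone}
\langle Y^\eps(u,x)-Y^\eps(\tilde u,x),\,u-\tilde u\rangle>0\qquad\text{for } u\neq\tilde u.
\end{equation}
Hence $T^\eps$ is injective. The same lemma gives $\partial_u\eta_j^\eps=\varrho_j^\eps\geq\Delta\Phi^\eps_{j,0}\geq0$. The determinant is monotone on positive semidefinite matrices, so by \eqref{eq_ridge}
\[
|\det DT^\eps|=\det\Big(\sum_j\varrho_j^\eps(\zeta_j)\,b_j\otimes b_j\Big)\geq\MA(\Psi).
\]
The change of variables formula now shows that $\vol(T^\eps(O))$ is at least the right-hand side of \eqref{ineq_masslower}.

As $\eps\to0$, the maps $T^\eps$ converge to $T$ uniformly on $\overline O$. By \eqref{ineq_usc},
\[
\vol\big(T(\{\HH\leq1+2\beta\})\big)\geq\frac{\gamma^{2n}}{n!}\prod_{k=1}^nc_{p_k}.
\]
Finally let $\gamma\to1$ and $\beta\to0$, using \eqref{ineq_usc} once more.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_functions}]
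For real numbers $t_j$, Young's inequality gives
\[
V^*\Big(\sum_jt_jb_j\Big)=\max_\xi\sum_j\big(t_j\langle b_j,\xi\rangle-\psi_{p_j}(\langle b_j,\xi\rangle)\big)\leq\sum_j\psi_{p_j'}(t_j).
\]
Take $t_j=\eta_j(\zeta_j)$. By \eqref{eq_energy}, the point $(x,y)=T(z)$ satisfies $V(x)+V^*(y)\leq\HH(z)$. Therefore $T(\{\HH\leq1\})\subseteq\Sigma_1(V)$, and Proposition \ref{prop_main} yields
\[
\vol(\Sigma_1(V))\geq\frac1{n!}\min_I\prod_{i\in I}c_{p_i}.
\]
The function $V/h$ has the same form as $V$, with $b_j$ replaced by $h^{-1/p_j}b_j$, so the same bound holds for it. The inequality now follows from \eqref{eq_layer}. If $N=n$, a linear change of variables reduces to the case where the $b_j$ are the standard basis, and both integrals factor.
\end{proof}

\section{The Volume Product of $L_p$-Zonoids}\label{sec_bodies}

We return to a single exponent $p$ and a measure $\mu$ as in Theorem \ref{thm_bodies}. For $z=u+ix\in\C^n$ define
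\[
\HH_\mu(z)=\int H(\langle b,z\rangle)\,d\mu(b),\qquad
T_\mu(z)=\Big(x,\ \int\eta(\langle b,z\rangle)\,b\,d\mu(b)\Big).
\]
The function $\HH_\mu$ is continuous, homogeneous of degree $p$ and positive away from the origin, so $\Omega_\mu=\{\HH_\mu\leq1\}$ is compact. The map $T_\mu$ is continuous, and it is injective by the argument used for \eqref{ineq_monotone}.

\begin{lemma}\label{lem_measure}
We have $\vol(T_\mu(\Omega_\mu))\geq c_p^n/n!$.
\end{lemma}

\begin{proof}
Suppose first that $\mu=\sum_j\lambda_j\delta_{v_j}$ is finitely supported. By \eqref{eq_homog}, $\HH_\mu$ and $T_\mu$ are the maps $\HH$ and $T$ for the vectors $b_j=\lambda_j^{1/p}v_j$, and Proposition \ref{prop_main} applies.

In general, let $\mu_k\to\mu$ weakly, where the $\mu_k$ are finitely supported. For large $k$ their supports span $\R^n$. By equicontinuity of the integrands, $\HH_{\mu_k}\to\HH_\mu$ and $T_{\mu_k}\to T_\mu$ locally uniformly. By homogeneity, for each $\beta>0$ we have $\Omega_{\mu_k}\subseteq(1+\beta)\Omega_\mu$ when $k$ is large. So every neighbourhood of $T_\mu(\Omega_\mu)$ eventually contains $T_{\mu_k}(\Omega_{\mu_k})$, and \eqref{ineq_usc} finishes the proof.
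\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_bodies}]
Let
\[
V(x)=\psi_p(h(Z,x))=\int\psi_p(\langle b,x\rangle)\,d\mu(b),\qquad \mathcal E(x,y)=V(x)+V^*(y).
\]
Fix $z\in\C^n$, write $T_\mu(z)=(x,y)$, and let $\xi\in\R^n$ attain the maximum that defines $V^*(y)$. By \eqref{ineq_young},
\begin{equation}\label{ineq_holder}
\begin{split}
V^*(y)&=\int\big(\eta(\langle b,z\rangle)\langle b,\xi\rangle-\psi_p(\langle b,\xi\rangle)\big)\,d\mu(b)\\
&\leq\int\psi_{p'}\big(\eta(\langle b,z\rangle)\big)\,d\mu(b).
\end{split}
\end{equation}
Together with \eqref{eq_energy} this gives $\mathcal E\circ T_\mu\leq\HH_\mu$, so that
\begin{equation}\label{eq_inclusion}
T_\mu(\Omega_\mu)\subseteq\Sigma_1(V).
\end{equation}
Inequality \eqref{ineq_main} now follows from Lemma \ref{lem_measure} and \eqref{eq_phase}.

We turn to the equality cases. If $\mu$ is supported on $n$ lines, then $Z$ is a linear image of $B_{p'}^n$, and for such a body equality holds. Suppose now that equality holds and that $\mu$ is not supported on $n$ lines. We shall show that $p=2$.

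By Lemma \ref{lem_measure} and \eqref{eq_phase}, the two sets in \eqref{eq_inclusion} have the same volume. The first is compact and the second is a convex body, so they coincide. Since $T_\mu$ is injective,
\[
\{\mathcal E\circ T_\mu\leq1\}=\{\HH_\mu\leq1\}.
\]
By \eqref{eq_homog} both functions are homogeneous of degree $p$, hence they are equal. Thus equality holds in \eqref{ineq_holder} for every $z$.

Let $\sigma=\eta\spow{p'-1}$. This function is continuous on $\C$, and $\sigma(\lambda\zeta)=\lambda\sigma(\zeta)$ for real $\lambda$. The equality case of \eqref{ineq_young} shows that for every $z\in\C^n$ there is $\xi\in\R^n$ with
\begin{equation}\label{eq_linear}
\sigma(\langle b,z\rangle)=\langle b,\xi\rangle\qquad\text{for all } b\in\operatorname{supp}\mu .
\end{equation}

The support of $\mu$ contains a basis $v_1,\ldots,v_n$. By assumption it also contains a vector $\sum_i\alpha_iv_i$ with at least two non-zero coefficients, say $\alpha_1$ and $\alpha_2$. Given $\zeta,\tilde\zeta\in\C$, choose $z$ with
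\[
\langle v_1,z\rangle=\zeta/\alpha_1,\qquad\langle v_2,z\rangle=\tilde\zeta/\alpha_2,\qquad\langle v_i,z\rangle=0\ \text{ for } i>2.
\]
Then \eqref{eq_linear} gives $\sigma(\zeta+\tilde\zeta)=\sigma(\zeta)+\sigma(\tilde\zeta)$. So $\sigma$ is real-linear. It vanishes on the imaginary axis, and therefore $\sigma(\zeta)=c\re\zeta$ for some constant $c$.

Evaluate this at $\zeta=F(e^{i\theta})$. By \eqref{eq_flow} we obtain $s'=\kappa c\,r$, that is,
\[
ka_k=\kappa c\,a_k\qquad\text{for all } k.
\]
Hence only one coefficient $a_k$ is non-zero. Since $s>0$ on $(0,\pi)$, we must have $s(\theta)=a_1\sin\theta$. Then $|t|^{p'}=|s'/\kappa|^p$ is a multiple of $|\cos\theta|^p$, and the equation $\psi_p(s)+\psi_{p'}(t)=1$ takes the form
\[
A_1|\sin\theta|^p+A_2|\cos\theta|^p=1.
\]
The values $\theta=0$ and $\theta=\pi/2$ give $A_1=A_2=1$, and then $\theta=\pi/4$ gives $p=2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_sections}]
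The body $P_EB_{p'}^N$ is the polar of $B_p^N\cap E$ inside $E$. Its support function at $x\in E$ is $(\sum_j|\langle P_Ee_j,x\rangle|^p)^{1/p}$, so it is an $L_p$-zonoid and Theorem \ref{thm_bodies} applies. The vectors $P_Ee_j$ lie on the lines spanned by the elements of a basis of $E$ exactly when the vectors of the dual basis have disjoint supports. This gives the equality case.
\end{proof}

\section{Open problems}\label{sec_open}

The volume product is invariant under duality, so Theorem \ref{thm_bodies} also holds for the quotients of $L_{p'}$. The proof treats one of the two operations at a time, because the complex structure is attached to the variable $x$.

\begin{problem}
Let $1<p<\infty$. Does $\ell_p^n$ minimize the volume product among all $n$-dimensional subspaces of quotients of $L_p$?
\end{problem}

For $p=1$ this class contains every normed space, and the statement is \eqref{ineq_mahler}. A second question concerns the scalars. Its analogue of Section \ref{sec_planar} would require domains in $\C^2$, where the Riemann map is not available.

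\begin{problem}
Does the complex space $\ell_p^n$ minimize the volume product among the complex $n$-dimensional subspaces of complex $L_p$?
\end{problem}

\end{document}
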